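# Variational estimates in the modulation parameter for discrete polynomial Carleson operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $r$-variational estimates on $\ell^p(\mathbb Z^n)$, $1<p<\infty$, for discrete oscillatory singular integrals, with the variation taken in a coefficient of the polynomial phase. The truncation and all other coefficients, including the linear ones, may be chosen freely at each point. The admissible $r$ are read off from a discrete restriction estimate at a single scale. On $\mathbb Z$ we obtain $r>\max\{2,p'\}$ for the linear coefficient and $r>\max\{4,2p'\}$ for the quadratic one, and neither threshold can be lowered. This answers a question of Chen and Wan, and gives a common strengthening of the variation-norm Carleson theorem and the polynomial Carleson theorem.

## 1. Introduction

### 1.1. Motivation and main results

A maximal inequality shows that a family of operators stays bounded at almost every point. A variational inequality also limits how often the family can oscillate. For oscillatory singular integrals one may ask for such an inequality in the truncation or in the modulation. This paper concerns the modulation, for operators on the integer lattice.

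Let $\mathcal P_d$ be the space of real polynomials in $n$ variables of degree at most $d$. Let $K(y)=\Omega(y)|y|^{-n}$, where $\Omega\in C^1(\mathbb R^n\setminus\{0\})$ is homogeneous of degree zero and has mean zero on the sphere. With $e(t)=e^{2\pi it}$, put
$$\mathscr C_N^Qf(x)=\sum_{0<|y|\le N}f(x-y)\,e(Q(y))\,K(y)\qquad(x\in\mathbb Z^n,\ Q\in\mathcal P_d).\tag{1.1}$$
Fix a nonzero homogeneous polynomial $P$ with integer coefficients and degree $1\le k\le d$. We study
$$\mathscr V_P^rf(x)=\sup_{N\ge1}\ \sup_{Q\in\mathcal P_d}\ \big\|\lambda\mapsto\mathscr C_N^{\lambda P+Q}f(x)\big\|_{\mathbf V^r([0,1])},\tag{1.2}$$
where $\mathbf V^r$ is the $r$-variation norm of Subsection 2.1.

For linear phases on $\mathbb R$, the maximal theory begins with Carleson [Ca]. Oberlin, Seeger, Tao, Thiele and Wright [OSTTW] bounded the variation in the frequency for $r>\max\{2,p'\}$, and a version along the primes appears in [FKMS]. For polynomial phases on $\mathbb R^n$, the maximal theorem is due to Stein and Wainger [SW] in the absence of linear terms, and to Lie [Li] and Zorin-Kranich [ZK] in general. Guo, Roos and Yung [GRY] treated the variation in $\lambda$ for the phases $\lambda|y|^\alpha$. Becker, Jamneshan and Thiele [BJT] treated the variation in the truncation.

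On the lattice, Krause and Roos [KR1, KR2] proved the maximal theorem for the phases $\lambda|y|^{2m}$, and Krause [Kr] did so for all polynomials without linear terms. Chen and Wan [CW] estimated the variation in $N$ for the phases $\lambda(x)|y|^{2m}$, and raised the problem of the variation in $\lambda$. That problem has an arithmetic side, because $\mathscr C_N^{\lambda P}$ fluctuates near every rational $\lambda$. The effect is already visible for the series $\sum e(\lambda y^2+\theta y)/y$, whose weak quartic variation in $\lambda$ was bounded by Oskolkov and Chakhkiev [OC].

We call $s\in[2,\infty)$ a *restriction exponent* for $P$ if, for every $\epsilon>0$, every $N\ge1$ and all coefficients $b$,
$$\Big\|\sum_{|y|\le N}b(y)e(\lambda P(y))\Big\|_{L^s(\lambda\in[0,1])}\lesssim_\epsilon N^{\frac n2-\frac ks+\epsilon}\|b\|_{\ell^2}.\tag{1.3}$$
Our main result shows that this single-scale inequality suffices.

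**Theorem 1.1.** *Suppose that $k\ge2$, or that $k=n=1$. Let $s$ be a restriction exponent for $P$. If $1<p<\infty$ and $r>\frac s2\max\{2,p'\}$, then*
$$\|\mathscr V_P^rf\|_{\ell^p(\mathbb Z^n)}\lesssim\|f\|_{\ell^p(\mathbb Z^n)}.\tag{1.4}$$

The second result supplies restriction exponents and necessary conditions. Put $s_1=2$, $s_2=4$, and $s_k=k(k+1)$ for $k\ge3$.

**Theorem 1.2.** *(i) Every $P$ has a restriction exponent. One may take $s=s_k$ for $y^k$ when $n=1$, $s=s_m$ for $|y|^{2m}$ when $n\ge2$, and $s=2$ for the norm form of a number field of degree $n$.*

*(ii) If $\Omega\not\equiv0$ and (1.4) holds, even with $Q=0$ in (1.2), then $r>kp'/n$ and $r\ge2k/n$.*

We add some comments on these theorems.

- The sufficient and necessary conditions meet in the cases below. In each, (1.4) holds above the threshold and fails below it. For $p\le2$ it also fails at the threshold.

| $P$ | dimension | threshold for $r$ |
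|---|---|---|
| $y$ | $1$ | $\max\{2,p'\}$ |
| $y^2$ | $1$ | $\max\{4,2p'\}$ |
| $y_1^2+y_2^2$, or any norm form | $n=k$ | $\max\{2,p'\}$ |

- For the phases $\lambda|y|^{2m}$ of [CW] we obtain a finite $r$ for all $n$, $m$ and $p$. For $y^k$ with $k\ge3$, the conjectured restriction exponent $2k$ would give the sharp threshold. We do not claim optimality outside the table, and we do not treat $k=1$ with $n\ge2$.

- The case $r=\infty$ is a modulation-invariant maximal inequality of the kind proposed in [KR1]. We need it for interpolation and prove it along the way.

- By Calderón transference, (1.4) holds in every measure-preserving $\mathbb Z^n$-system. By dilation and Riemann sums it holds on $\mathbb R^n$, with $\lambda\in\mathbb R$. For $k=n=1$ the latter statement contains the theorems of both [OSTTW] and [Li]. Our proof of that case uses the sparse form [DDU] of [OSTTW]. For $k\ge2$ we use no Carleson-type theorem.

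### 1.2. Overview of the proof

We work pointwise, off an exceptional set. For each small $\delta$ we approximate $\lambda\mapsto\mathscr C_N^{\lambda P+Q}f(x)$, within $O(\delta^{1/3})$, by a function whose variation is $O(\delta^{-\epsilon})$. There are four ingredients.

- An energy decrement argument, in the spirit of [FK], gives a list of $\delta^{-O(1)}$ phases that accounts for every local correlation of size $\delta$, at all scales at once.

- Scales without such a correlation contribute $O(\delta^{1/2})$. Sorting scales by the size of local coefficients, and removing exceptional sets by high integrability, is Carleson's original scheme [Ca]; see also [DLTT].

- For $k\ge2$, the line of phases $\{\lambda P(x-\cdot)+\Theta\}$ turns as $x$ moves. We deduce that, for most $x$, the resonant $\lambda$ on any such line lie in a single translate of the major arcs.

- On major arcs of height $H$, the Gram matrix of the functions $e(\lambda P)$ is almost independent of the scale. This converts the loss $N^\epsilon$ in (1.3) into $H^\epsilon$. We then sum over scales with Hilbert-valued singular integrals and square functions, splitting the kernel much as in [GRY].

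### 1.3. Organization

Section 2 collects preliminaries. Section 3 reduces Theorem 1.1 to three propositions. Section 4 contains auxiliary results, and Sections 5–7 prove the propositions. Section 8 proves Theorem 1.2.

### 1.4. Notation

We write $\mathbb T=\mathbb R/\mathbb Z$, and $\|t\|$ for the distance from $t\in\mathbb R$ to $\mathbb Z$. For $E\subset\mathbb Z^n$, $|E|$ is its cardinality and $\langle g\rangle_E$ is the average of $g$ over it. Balls $B(x,t)$ are lattice balls, $M$ is the Hardy–Littlewood maximal operator, and $M_pf=(M|f|^p)^{1/p}$.

A dyadic cube $I$ has side $2^{j(I)}\ge1$, and $I^*$ is its concentric dilate by $20$. The dyadic cube of side $2^j$ containing $x$ is $I_j(x)$. Implicit constants may depend on $n,d,P,K$ and on all fixed exponents. The exponent $C$ in $\delta^{-C}$ may change from line to line, but depends only on $n,d,P,p$.

## 2. Preliminaries

### 2.1. Variation norms

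For a function $u$ from an ordered set $\omega$ to a normed space, let
$$\|u\|_{\mathbf V^r(\omega)}=\sup_t\|u(t)\|+\sup_{t_0<\dots<t_m}\Big(\sum_i\|u(t_i)-u(t_{i-1})\|^r\Big)^{1/r}.$$
On $\mathbb T$ we compute this over one period; the choice of period affects only a constant factor. If $u$ vanishes outside a union of disjoint intervals $\omega$, then
$$\|u\|_{\mathbf V^r}\lesssim\Big(\sum_\omega\|u\|^r_{\mathbf V^r(\omega)}\Big)^{1/r}.\tag{2.1}$$
For $\varrho<r$ we also have
$$\|u\|_{\mathbf V^r}\lesssim\|u\|_\infty^{1-\varrho/r}\|u\|_{\mathbf V^\varrho}^{\varrho/r}.\tag{2.2}$$
The next lemma is a form of Bourgain's entropy argument [Bo].

**Lemma 2.1.** *Let $1\le\varrho<r<\infty$, and let $(v_j)$ be a finite sequence in $\ell^r(\Gamma)$. Then*
$$\Big(\sum_{\gamma\in\Gamma}\|(v_j(\gamma))_j\|_{\mathbf V^r}^r\Big)^{1/r}\lesssim\|(v_j)_j\|_{\mathbf V^\varrho}.$$

*Proof.* Normalize the right side to be $1$. For $t\ge0$, let $v^t$ be the step sequence that is reset to $v_j$ whenever $v_j$ has moved by more than $2^{-t}$. It is within $2^{-t}$ of $v$ and has $O(2^{\varrho t})$ steps. Hence the left side for $v^{t+1}-v^t$ is $O(2^{-t}2^{\varrho t/r})$, and for $v^0$ it is $O(1)$. Sum over $t$. ∎

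### 2.2. Kernels and local sizes

Fix a smooth radial $\chi$ with $1_{|y|\le1}\le\chi\le1_{|y|<2}$. Put $K_j(y)=K(y)(\chi(2^{-j}y)-\chi(2^{1-j}y))$, so that $K=\sum_{j\ge0}K_j$ on $\mathbb Z^n\setminus\{0\}$. Let $\varphi_j$ be the multiple of $\chi(2^{-j}\cdot)$ with $\sum_{\mathbb Z^n}\varphi_j=1$.

For $g$ with values in a finite-dimensional Hilbert space, define the *size*
$$\mathfrak a_j(x,g)=\sup_\phi\Big\|\sum_zg(z)\phi(z)\Big\|.$$
Here $\phi$ is supported in $B(x,2^{j+3})$, is bounded by $2^{-jn}$, and has Lipschitz constant at most $2^{-j(n+1)}$. For $\varrho>2$ put
$$\mathcal S_{j_0,J}\,g(x)=\Big\|\Big(\sum_{i=j}^JK_i*g(x)\Big)_{j_0\le j\le J}\Big\|_{\mathbf V^\varrho}+\big\|(\varphi_j*g(x))_{j_0\le j\le J}\big\|_{\mathbf V^\varrho}.$$
Uniformly in $J$ and in the Hilbert space,
$$\|\mathcal S_{0,J}\,g\|_{\ell^{p_1}}\lesssim\|g\|_{\ell^{p_1}}\qquad(\varrho\le p_1<\infty).\tag{2.3}$$
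For scalar functions on $\mathbb R^n$ this is contained in [JSW, Theorems 1.1 and 1.2]. Replacing integrals by sums costs $O(2^{-j}Mg)$ at scale $j$. The Hilbert-valued case follows by pairing $g$ with a Gaussian vector.

### 2.3. Polynomial phases

For $\Theta\in\mathcal P_d$, write $\Theta(x-y)=\sum_\alpha\Theta_\alpha(x)y^\alpha$ and set
$$\|\Theta\|_{x,j}=\max_{1\le|\alpha|\le d}2^{j|\alpha|}\|\Theta_\alpha(x)\|.$$
This satisfies the triangle inequality. Moreover, for lattice points with $|x-x'|\lesssim2^j$,
$$2\|\Theta\|_{x,j-1}\le\|\Theta\|_{x,j}\le2^d\|\Theta\|_{x,j-1},\qquad\|\Theta\|_{x',j}\lesssim\|\Theta\|_{x,j}.\tag{2.4}$$
Suppose that $\|\Theta-R\|_{x,j}\le1$, and let $\zeta=e(\Theta(x)-R(x))$. On $B(x,2^{j+3})$, the function $e(\Theta-R)$ is $\zeta+O(\|\Theta-R\|_{x,j})$ and has Lipschitz constant $O(2^{-j})$. Therefore
$$\begin{gathered}\mathfrak a_j(x,fe(R))\lesssim\mathfrak a_j(x,fe(\Theta)),\\ |K_j*(fe(\Theta))(x)-\zeta K_j*(fe(R))(x)|\lesssim\|\Theta-R\|_{x,j}\,Mf(x).\end{gathered}\tag{2.5}$$

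We use two standard Diophantine facts. They follow from [GT, Theorem 8.6 and its erratum] and [GT, Lemma 3.2].

**Lemma 2.2.** *There is $C=C(n,d)$ such that the following hold for $0<\eta<1/2$.*

*(i) If $x\in I$, $\Theta\in\mathcal P_d$ and $|\langle e(\Theta)\rangle_I|\ge\eta$, then $\|q\Theta\|_{x,j(I)}\le\eta^{-C}$ for some integer $1\le q\le\eta^{-C}$.*

*(ii) Let $N\ge\eta^{-C}$ and $0<\sigma\le\eta^C$. If $\|\nu u+\nu_0\|\le\sigma$ for at least $\eta N$ integers $u\in[0,N)$, then $\|q\nu\|\le\eta^{-C}\sigma/N$ for some integer $1\le q\le\eta^{-C}$.*

## 3. Proof of Theorem 1.1 and reduction of (1.4)

### 3.1. Estimates at a single scale

Let $H=2^L$ with $L\ge2$ an integer. Let $\Gamma_H\subset\mathbb T$ be the set of rationals with denominator at most $H$. Define the major arcs
$$\mathfrak M_j(\gamma)=\{\lambda:\|\lambda-\gamma\|\le(H2^{-j})^k\},\qquad\mathfrak M_j=\bigcup_{\gamma\in\Gamma_H}\mathfrak M_j(\gamma).$$
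They shrink as $j$ grows, and they are disjoint for $j\ge9kL$.

**Lemma 3.1.** *Let $b$ be supported in $[-2^{j+1},2^{j+1}]^n$ with $\|b\|_2\le2^{-jn/2}$, and put $u(\lambda)=\sum_yb(y)e(\lambda P(y))$. Then*
$$\|u\|_{\mathbf V^s(\mathbb T)}\lesssim2^{\epsilon j},\tag{3.1}$$
*and one may take $\epsilon=0$ if $k=n=1$. If $j\ge9kL$, then*
$$\Big(\sum_{\gamma\in\Gamma_H}\|u\|^s_{\mathbf V^s(\mathfrak M_j(\gamma))}\Big)^{1/s}\lesssim H^\epsilon.\tag{3.2}$$

*Proof.* Put $N=2^j$. Let $u_m$ be defined like $u$, with $b$ replaced by $b\,(P/CN^k)^m$, where $C$ is large enough that this is dominated by $|b|$. Let $\omega$ be an interval of length $N^{-k}$, and let $\lambda_\omega\in\omega$. Expanding $e((\lambda-\lambda_\omega)P)$ in a power series gives
$$\|u\|_{\mathbf V^1(\omega)}\lesssim\sum_{m\ge0}\frac{(C')^m}{m!}|u_m(\lambda_\omega)|.\tag{3.3}$$
Partition $\mathbb T$ into $N^k$ such intervals, average over the points $\lambda_\omega$, and apply (1.3). This yields
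$$\Big(\sum_\omega\|u\|^s_{\mathbf V^1(\omega)}\Big)^{1/s}\lesssim N^\epsilon,\tag{3.4}$$
and hence (3.1). If $k=n=1$, Plancherel's identity gives (3.4) with $s=2$ and no loss.

For (3.2), it suffices by (3.3) to bound the $\ell^s$ norm of the values $u(\gamma+vN^{-k})$, where $\gamma\in\Gamma_H$, $v\in\mathbb Z$ and $|v|\le H^k$. By duality, we must show that
$$D_N(c):=\Big\langle\Big|\sum_{\gamma,v}c_{\gamma,v}\,e\big((\gamma+vN^{-k})P\big)\Big|^2\Big\rangle_{[-2N,2N]^n}\lesssim H^{2\epsilon}\qquad\text{when }\|c\|_{s'}\le1.$$
For $N_0=H^{9k}$ this follows from (3.4), since the sample points are $N_0^{-k}$-separated.

For $N\ge N_0$, expand the square. The denominator of $\gamma-\gamma'$ is at most $H^2$. Splitting into residue classes and using the homogeneity of $P$, we find that each average equals
$$S(\gamma-\gamma')\cdot4^{-n}\int_{[-2,2]^n}e((v-v')P(t))\,dt+O(H^{k+2}/N),$$
where $S(\gamma-\gamma')$ is the mean of $e((\gamma-\gamma')P)$ over a period. The main term is independent of $N$, and there are $O(H^{2k+4})$ terms. Thus $D_N(c)=D_{N_0}(c)+O(1)$. ∎

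### 3.2. Three propositions

Fix $1<p<\infty$ and a finitely supported $f$. Let $\delta_0$ be a sufficiently small power of $2$, and let $\delta$ range over the powers of $2$ in $(0,\delta_0]$.

Call $x$ *good* if $M_pf(x)\le\delta_0^2$. Only $O(\|f\|_p^p)$ points are not good. When $x$ is understood, we write $\mathfrak a_j(\Theta)=\mathfrak a_j(x,fe(\Theta))$. At a good point all these sizes are at most $\delta_0$.

**Proposition 3.2 (Resonant phases).** *There is a positive integer $C_1$ with the following property. For each $\delta$, put $H=\delta^{-C_1}$. There are a set $E_\delta$ and a finite family $\mathcal R_\delta$ of pairs $(I,R)$, with $I$ dyadic and $R\in\mathcal P_d$, such that*
$$|E_\delta|\lesssim\delta\|f\|_p^p,\qquad\sum_{(I,R)\in\mathcal R_\delta}|I|\lesssim H\|f\|_p^p,$$
*and such that, for every good $x\notin E_\delta$ and every $\Theta\in\mathcal P_d$:*

*(i) If $\mathfrak a_j(\Theta)>\delta$, then some $(I,R)\in\mathcal R_\delta$ satisfies $x\in I$, $j(I)\ge j$ and $\|\Theta-R\|_{x,j}\le\delta H$.*

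*(ii) If $k\ge2$, $j\le j'$, $\mathfrak a_{j'}(\Theta)>\delta$ and $\mathfrak a_j(\Theta+\lambda P(x-\cdot))>\delta$, then $\lambda\in\mathfrak M_j$.*

**Proposition 3.3 (Minor arcs estimate).** *There is a set $E$ with $|E|\lesssim\|f\|_p^p$ such that, for every good $x\notin E$, every $\Theta\in\mathcal P_d$ and all $0\le j_0\le j_1$,*
$$\Big|\sum_{j=j_0}^{j_1}K_j*(fe(\Theta))(x)\Big|\lesssim\max_{j_0\le j\le j_1}\mathfrak a_j(\Theta)^{1/2}.$$

Given $H=2^L$, put $w_j=1_{\mathfrak M_j}$ if $k\ge2$ and $j\ge10kL$, and put $w_j=1$ otherwise.

**Proposition 3.4 (Major arcs estimate).** *Let $r>s$ and $\epsilon>0$. For every dyadic cube $I$ and every function $g$, there is $E\subset I$ with $|E|\lesssim H^{-2}|I|$ such that the following holds. If $x\in I\setminus E$, $M_2g(x)\le1$ and $j_2\le j(I)$, then the function*
$$\lambda\mapsto\sum_{0\le j\le j_2}w_j(\lambda)\sum_yK_j(y)e(\lambda P(y))g(x-y)\tag{3.5}$$
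*is uniformly within $O(H^{-1})$ of a function whose $\mathbf V^r(\mathbb T)$ norm is $O(H^\epsilon)$.*

### 3.3. Proof of Theorem 1.1, accepting the propositions

Given $N$, put $\widetilde K_j=K_j1_{|y|\le N}$, and let $J$ be the last index with $\widetilde K_J\ne0$. Then $\widetilde K_j=K_j$ for $j\le J-2$.

*Step 1: the case $r=\infty$.* The last two scales contribute $O(Mf(x))$. Proposition 3.3 therefore gives $\mathscr V_P^\infty f\lesssim1$ outside a set of size $O(\|f\|_p^p)$. By homogeneity and Marcinkiewicz interpolation, $\mathscr V^\infty_P$ is bounded on $\ell^p$ for all $1<p<\infty$.

*Step 2: the case $p\ge2$ and $r>s$.* Fix $\varrho\in(s,r)$ and a small $\epsilon>0$. Remove the points that are not good, all the sets $E_\delta$, and the set from Proposition 3.3. For each $\delta$ and each $(I,R)\in\mathcal R_\delta$, also remove the set from Proposition 3.4 for $g=fe(R)$, $H=\delta^{-C_1}$ and the exponent $\varrho$. In total we remove $O(\|f\|_p^p)$ points.

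Fix a remaining point $x$, and fix $N$ and $Q$. Set
$$\Theta_\lambda(z)=(\lambda P+Q)(x-z),\qquad U_j(\lambda)=\widetilde K_j*(fe(\Theta_\lambda))(x),\qquad U=\sum_jU_j.$$
Thus $U(\lambda)=\mathscr C_N^{\lambda P+Q}f(x)$.

Smooth the sharp cutoff over a layer of relative width $\eta$. Since $M_2f(x)\le1$, this gives $|U_j(\lambda)|\lesssim\eta^{-1}\mathfrak a_j(\Theta_\lambda)+\eta^{1/2}$. If $\eta\le2^{-j}$, the cutoff is already Lipschitz enough on the lattice, and no smoothing is needed. We optimize in $\eta$ for the last two scales and use Proposition 3.3 for the others, obtaining
$$\Big|\sum_{j=j_0}^JU_j(\lambda)\Big|\lesssim\max_{j_0\le j\le J}\mathfrak a_j(\Theta_\lambda)^{1/3}.\tag{3.6}$$

We claim that for each $\delta$ there is a function $u_\delta$ with
$$\|U-u_\delta\|_\infty\lesssim\delta^{1/3},\qquad\|u_\delta\|_{\mathbf V^\varrho(\mathbb T)}\lesssim\delta^{-C\epsilon}.\tag{3.7}$$
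If $\mathfrak a_j(\Theta_\lambda)\le\delta$ for all $j\le J$ and all $\lambda$, take $u_\delta=0$. Otherwise, let $j_1\le J$ be the largest scale at which some $\lambda$ has $\mathfrak a_{j_1}(\Theta_\lambda)>\delta$. After translating $\lambda$, we may assume that this happens at $\lambda=0$.

For each $\lambda$, the scales $j\le J$ with $j>j_1$ or $w_j(\lambda)=0$ form a terminal interval. On it we have $\mathfrak a_j(\Theta_\lambda)\le\delta$, by the choice of $j_1$ and Proposition 3.2(ii). So (3.6) gives
$$U=\sum_{j\le j_1}w_jU_j+O(\delta^{1/3}).$$
Put $j_2=j_1-L$. By Lemma 3.1 and (2.1), the terms with $j_2<j\le j_1$ have total $\mathbf V^s$ norm $O(LH^{C\epsilon})$.

For the other terms, take the pair $(I,R)$ given by Proposition 3.2(i) for $\Theta_0$ and $j_1$. By (2.4), $\|\Theta_0-R\|_{x,j}\le\delta2^{j-j_2}$ for $j\le j_2$. By (2.5), the sum $\sum_{j\le j_2}w_jU_j$ is therefore within $O(\delta)$ of a unimodular constant times (3.5), with $g=fe(R)$. Proposition 3.4 now proves (3.7).

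By (2.2) and (3.7),
$$\|u_{\delta/2}-u_\delta\|_{\mathbf V^r}\lesssim\delta^{(1-\varrho/r)/3-C\epsilon}.$$
This is summable over $\delta$ when $\epsilon$ is small. Hence $\|U\|_{\mathbf V^r}\lesssim1$, uniformly in $N$ and $Q$. Thus $\mathscr V_P^r$ is of weak type $(p,p)$ for all $p\ge2$, and so it is bounded on $\ell^p$ for $p>2$.

*Step 3: interpolation.* Fix choices of $N$, $Q$ and the partition of $[0,1]$ at each point. The increments then define a linear operator into $\ell^p(\ell^r)$. Interpolate between Step 2, with $(p,r)$ near $(2,s)$, and Step 1, with $p$ near $1$. This gives (1.4) for $1<p\le2$ and $r>sp'/2$. ∎

## 4. Auxiliary results

### 4.1. Singular integrals of functions of small size

The next lemma adapts the Calderón–Zygmund decomposition of distributions [St, Chapter III].

**Lemma 4.1.** *Let $I$ be dyadic, $J=j(I)$, and $E\subset I$. Let $g$ be Hilbert-valued. Suppose that each $x\in E$ has an index $0\le j_0(x)\le J$ such that $\mathfrak a_j(x,g)\le1$ for $j_0(x)\le j\le J$. Then, for $\varrho\le p_1<\infty$,*
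$$\sum_{x\in E}\big(\mathcal S_{j_0(x),J}\,g(x)\big)^{p_1}\lesssim|I|.$$

*Proof.* The function $\rho(z)=\min_{x\in E}(|z-x|+2^{j_0(x)})$ is $1$-Lipschitz and at least $1$. Take a Whitney partition of unity $\{\chi_W\}$ on $\mathbb Z^n$, subordinate to boundedly overlapping balls $W=B(z_W,r_W)$ with $r_W=\rho(z_W)/10$. The functions $\chi_W\ge0$ have Lipschitz constant $O(1/r_W)$ and satisfy $\sum_z\chi_W(z)\sim r_W^n$.

If $x\in E$, $j\ge j_0(x)$ and $W$ meets $B(x,2^{j+1})$, then $r_W\le2^j/3$. We keep only the balls that meet some $B(x,2^{J+1})$ with $x\in E$. They lie in a fixed dilate of $I$.

For such a ball, let $x'\in E$ attain the minimum in $\rho(z_W)$, and put $j'=\min\{J,\lceil\log_2\rho(z_W)\rceil\}$. Then $j_0(x')\le j'\le J$, $2^{j'}\sim r_W$ and $W\subset B(x',2^{j'+3})$. The hypothesis at $x'$ shows that $\|\sum g\phi\|\lesssim1$ for every $\phi$ supported in $W$ with $|\phi|\lesssim r_W^{-n}$ and Lipschitz constant $O(r_W^{-n-1})$.

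Put $c_W=\sum g\chi_W/\sum\chi_W$ and $\tilde g=\sum_Wc_W\chi_W$. Then $\|\tilde g\|_\infty\lesssim1$, so (2.3) gives the required bound for $\tilde g$.

Each function $(g-c_W)\chi_W$ has sum zero. For $\Psi=K_j$ or $\Psi=\varphi_j$, we may therefore subtract $\Psi(x-z_W)$ from the kernel, and obtain
$$\|\Psi*((g-c_W)\chi_W)(x)\|\lesssim(2^{-j}r_W)^{n+1}\qquad(x\in E,\ j_0(x)\le j\le J).$$
The left side vanishes unless $r_W+|x-z_W|\lesssim2^j$. Summing over $j$ and $W$ gives
$$\mathcal S_{j_0(x),J}(g-\tilde g)(x)\lesssim\sum_W(M1_W(x))^{1+1/n}.$$
The Fefferman–Stein inequality completes the proof. ∎

### 4.2. A multi-frequency square function estimate

Let $o_I(g)$ be the supremum of $|\sum g\phi|$ over all $\phi$ that are supported in $I^*$, have sum zero, and have Lipschitz constant at most $2^{-j(I)(n+1)}$. These quantities form a discrete version of Wilson's intrinsic square function [Wi].

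Let $\Xi_H$ be the set of $\xi\in\mathbb T^n$ with $q\xi=0$ for some $1\le q\le H$. It is $H^{-2}$-separated and has at most $H^{n+1}$ elements. Put $e_\xi(z)=e(\xi\cdot z)$ and
$$\mathfrak b_I(g)=\inf_{g=g'+g''}\Big\{\langle|g'|^2\rangle_{I^*}^{1/2}+H^{2k+2}\sum_{\xi\in\Xi_H}o_I(g''e_\xi)\Big\}.$$
Both $o_I(g)$ and $\mathfrak b_I(g)$ depend only on the restriction of $g$ to $I^*$.

**Lemma 4.2.** *With the sums taken over all dyadic cubes,*
$$\sum_I|I|\,o_I(g)^2\lesssim\|g\|_2^2,\qquad\sum_I|I|\,\mathfrak b_I(g)^2\lesssim L\|g\|_2^2.$$

*Proof.* We first note that
$$\sum_{j(I)=j}|I|\,o_I(g)^2\lesssim\int_{\mathbb T^n}|\hat g(\theta)|^2\min\{2^j|\theta|,(2^j|\theta|)^{-1}\}^2\,d\theta.\tag{4.1}$$
For the part of $g$ with frequencies $|\theta|\le2^{-j}$, use Poincaré's inequality on $I^*$. Write the remaining part as the discrete divergence of a field $v$ with $|\hat v(\theta)|\lesssim|\theta|^{-1}|\hat g(\theta)|$, and sum by parts. This proves (4.1), and the first assertion follows.

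For the second, let $A=2k+n+4$. At scale $j$, obtain $g'$ by restricting $\hat g$ to
$$\{\theta:H^{-A}\le2^j|\theta-\xi|\le H^A\text{ for some }\xi\in\Xi_H\}.$$
Once $2^j>2H^{A+2}$, only the point $\xi$ nearest to $\theta$ can qualify. So each $\theta$ belongs to $O(L)$ of these sets, and the terms $g'$ contribute $O(L\|g\|_2^2)$. By (4.1), the terms $g''$ contribute $O(H^{4k+4}H^{2n+2}H^{-2A}\|g\|_2^2)$. ∎

### 4.3. A Diophantine lemma

Put $h_j(\nu)=\min_{q\ge1}\max\{q,\,2^{kj}\|q\nu\|\}$. Note that $h_j(\nu)\le2^{kj}$, and that $h_j(\lambda)\le H$ implies $\lambda\in\mathfrak M_j$.

**Lemma 4.3.** *Let $k\ge2$, let $C_0$ be a sufficiently large constant, and let $\eta>0$ be sufficiently small. Let $G$ be a real polynomial of degree at most $d$ in one variable, and write $G(t+u)=\sum_{m\ge0}G_m(t)u^m$. Call an integer $t$ exceptional at level $j$ if*
$$\|G_m(t)\|\le\eta^{-1}2^{-(k-1+m)j}\quad(m\ne1),\qquad h_j(G_1(t))>\eta^{-C_0}.$$
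*Then, among any $2^J$ consecutive integers, $O(\eta2^J)$ are exceptional at some level $j\le J$.*

*Proof.* Choose an exceptional $t$ of largest level $j$, delete the integers within $2^j$ of it, and repeat. The selected radii have sum $O(2^J)$. So it suffices to fix one selected $t$, and to show that $O(\eta2^j)$ integers within $2^j$ of it are exceptional at a level at most $j$.

Put $\nu=G_1(t)$. For integers $t'$ with $|t'-t|\le2^j$, Taylor's formula gives
$$\|G_1(t')-\nu\|\lesssim\eta^{-1}2^{-kj},\qquad\|G_m(t')\|\lesssim\eta^{-1}2^{-(k-1+m)j}\quad(m\ge2).\tag{4.2}$$
Let $j_*$ be the least level that occurs among the points being counted, and put $N=2^{j_*}$. The first inequality in (4.2), applied to a point of level $j_*$, shows that
$$N^k\ge h_{j_*}(\nu)\gtrsim\eta^{1-C_0}.\tag{4.3}$$

Every point being counted satisfies $\|G\|\le\eta^{-1}N^{1-k}$. Cover these points by $O(2^j/N)$ intervals $[t',t'+N)$ with $|t'-t|\le2^j$. By (4.2), a counted point $t'+u$ in such an interval satisfies
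$$\|G(t')+\nu u\|\lesssim\eta^{-1}N^{1-k}.$$
Suppose that one interval contained $\eta N$ counted points. Since $k\ge2$, (4.3) allows us to apply Lemma 2.2(ii), which gives $h_{j_*}(\nu)\lesssim\eta^{-C-1}$. This contradicts (4.3) when $C_0$ is large. ∎

## 5. Resonant phases: Proof of Proposition 3.2

### 5.1. Construction of the list

Put $B=3\max\{1,1/(p-1)\}$ and $f_\delta=f\,1_{\delta^B<|f|\le\delta^{-B}}$. Then
$$\|f_\delta\|_2^2\le\delta^{-C}\|f\|_p^p,\qquad M(f-f_\delta)(x)\le2\delta^3\quad\text{for good }x.\tag{5.1}$$

Start with the residual $F=f_\delta$. Go through the dyadic cubes in order of decreasing size. On a cube $I$, as long as some $R\in\mathcal P_d$ has $|\langle Fe(R)\rangle_I|>\delta^2$, put $c=\langle Fe(R)\rangle_I$, record $(I,R,c)$, and replace $F$ by $F-c\,e(-R)1_I$.

Nothing is recorded on very large cubes, and each step lowers $\|F\|_2^2$ by $|c|^2|I|$. So the process is finite, and
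$$\sum|c|^2|I|\le\|f_\delta\|_2^2.$$
Let $\tilde I$ be the dilate of $I$ by $\delta^{-3}$. Since $|c|>\delta^2$, Chebyshev's inequality and (5.1) give
$$\sum|c|\,1_{\tilde I}(x)\le\delta^{-C}\tag{5.2}$$
outside a set of size $O(\delta\|f\|_p^p)$. We put that set into $E_\delta$.

Now let $x\notin E_\delta$ be good, and suppose that $\mathfrak a_j(\Theta)>\delta$. Put $j'=\max\{0,j-2\log_2(1/\delta)\}$. Replace $f$ by $f_\delta$, and replace the test function by one that is constant on dyadic cubes of side $2^{j'}$. The total error is $O(\delta^2)$. Hence some such cube $I'$, within distance $O(2^j)$ of $x$, satisfies
$$|\langle f_\delta e(\Theta)\rangle_{I'}|\ge2\delta^2.$$

When the process leaves $I'$, the residual has correlation at most $\delta^2$ with $e(-\Theta)$ on $I'$. Therefore
$$\sum_{I\supset I'}|c|\,|\langle e(\Theta-R)\rangle_{I'}|\ge\delta^2.$$
All cubes in this sum satisfy $x\in\tilde I$. By (5.2), one of the recorded phases has $|\langle e(\Theta-R)\rangle_{I'}|\ge\delta^C$. Lemma 2.2(i) and (2.4) then give a polynomial $R_0\in\mathcal P_d$, with rational coefficients of common denominator at most $\delta^{-C}$, such that
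$$\|\Theta-R-R_0\|_{x,j}\le\delta^{-C}.\tag{5.3}$$

Let $\mathcal R_\delta$ consist of all pairs $(I'',R+R_0)$ obtained as follows. The triple $(I,R,c)$ is recorded, $I''$ is a dyadic cube of side $\delta^{-2}2^{j(I)}$ meeting $\tilde I$, and $R_0$ runs over the $\delta^{-C}$ rational polynomials above, modulo integer polynomials. Then
$$\sum_{\mathcal R_\delta}|I''|\le\delta^{-C}\|f\|_p^p,$$
and (5.3) proves assertion (i) once $C_1$ is large. After enlarging $E_\delta$ by Chebyshev's inequality, we may also assume that each $x\notin E_\delta$ lies in the cubes of at most $\delta^{-C}$ pairs of $\mathcal R_\delta$.

### 5.2. Proof of assertion (ii)

Choose a multi-index $\alpha$ such that the coefficient $P_\alpha$ of $y^\alpha$ in $P$ is nonzero. We may assume that $\alpha_1\ge1$. Let $\mathbf e_1$ be the first basis vector, and put $\alpha'=\alpha-\mathbf e_1$.

Take two pairs $(I,R),(I',R')\in\mathcal R_\delta$ with nested cubes, and put $D=R'-R$. On each line in the first coordinate direction through the smaller cube, apply Lemma 4.3 to
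$$G(t)=D_{\alpha'}(t,x_2,\dots,x_n).$$
We take $\eta=\delta^{C_2}$ with $C_2$ large, and we allow all levels up to the scale of the smaller cube. The exceptional points fill a proportion $O(\eta)$ of that cube.

We need only consider smaller cubes that are not contained in $E_\delta$. Each of these lies in the cubes of at most $\delta^{-C}$ pairs. So there are $O(\eta\delta^{-C}\|f\|_p^p)$ exceptional points in all, and we may add them to $E_\delta$.

Under the hypotheses of (ii), estimate (5.3) gives two pairs whose cubes contain $x$ and have scale at least $j$, such that
$$\|D-\lambda P(x-\cdot)\|_{x,j}\le2\delta^{-C}.$$
We have
$$G_m(x_1)=(-1)^m\binom{\alpha_1-1+m}{m}D_{\alpha'+m\mathbf e_1}(x).$$
Since $P$ is homogeneous and $|\alpha'|=k-1\ge1$, it follows that
$$\|G_m(x_1)\|\le\eta^{-1}2^{-(k-1+m)j}\quad(m\ne1),\qquad\|G_1(x_1)+\alpha_1P_\alpha\lambda\|\le\eta^{-1}2^{-kj}.$$
The point $x_1$ is not exceptional, so $h_j(G_1(x_1))\le\eta^{-C_0}$. Hence $h_j(\lambda)\lesssim\eta^{-C_0-1}$. Taking $C_1$ large gives $\lambda\in\mathfrak M_j$. ∎

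## 6. Minor arcs estimate: Proof of Proposition 3.3

### 6.1. One listed phase

Fix $\delta$, a pair $(I,R)\in\mathcal R_\delta$, and a constant $C_3$. Put $g=fe(R)$.

**Lemma 6.1.** *There is a subset of $I$, of size $O(\delta H^{-1}|I|)$, outside which the following holds. If $x\in I$ is good, $j_2\le j_4\le j(I)$, and $\mathfrak a_j(x,g)\le C_3\delta$ for $j_2\le j\le j_4$, then*
$$\Big|\sum_{j=j_2}^{j_4}K_j*g(x)\Big|\le\delta^{1/2}.$$

*Proof.* We first construct a small family of cubes on which to apply Lemma 4.1. Put $g'=f_\delta e(R)1_{I^*}$. By (5.1), the sizes of $g$ and $g'$ differ by $O(\delta^3)$ at good points of $I$, at all scales $j\le j(I)$.

For a dyadic $I'\subset I$ of scale $j$, let $\mu(I')$ be the value of $\varphi_j*g'$ at a fixed point of $I'$, and write $o(I')=o_{I'}(g')$. Subtracting a multiple of $\varphi_j$ from each test function shows that, for $x\in I'$,
$$\mathfrak a_j(x,g')\lesssim|\mu(I')|+o(I'),\qquad|\mu(I')-\varphi_j*g'(x)|\lesssim o(I').\tag{6.1}$$

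Declare $I$ to be a stopping cube. Below a stopping cube $S$, the next stopping cubes are the maximal $I'\subsetneq S$ with
$$o(I')>\delta\qquad\text{or}\qquad|\mu(I')-\mu(S)|>C_4\delta,$$
where $C_4$ is large. Suppose that two consecutive stopping cubes containing $x$ both have $o\le\delta$. Then (6.1) shows that $\varphi_j*g'(x)$ changes by at least $\delta$ between their scales. So the number of stopping cubes containing $x$ is at most
$$1+2\delta^{-2}\sum_{I'\ni x}o(I')^2+\delta^{-3}\|(\varphi_j*g'(x))_j\|_{\mathbf V^3}^3.$$
Since $|g'|\le\delta^{-B}1_{I^*}$, Lemma 4.2 and (2.3) show that the stopping cubes have total size $O(\delta^{-C}|I|)$. Call the stopping cubes and their children *tops*.

Let $x,j_2,j_4$ be as in the statement. If $I_{j_4}(x)$ is a stopping cube, put $T=I_{j_4}(x)$. Otherwise, take the smallest stopping cube containing $I_{j_4}(x)$, and let $T$ be its child containing $x$. In the second case, every cube between $I_{j_4}(x)$ and $T$ has $o\le\delta$, and its value of $\mu$ is within $2C_4\delta$ of $\mu(I_{j_4}(x))$. By (6.1), $\mu(I_{j_4}(x))=O(\delta)$. In both cases we conclude that, for a constant $C_5$,
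$$\mathfrak a_j(x,g)\le C_5\delta\qquad(j_2\le j\le j(T)).$$

On each top $T$, apply Lemma 4.1 to $g/(C_5\delta)$ with $\varrho=3$. We use all $x\in T$ at which the size at scale $j(T)$ is at most $C_5\delta$, and we take $j_0(x)$ as small as possible. This gives
$$\mathcal S_{j_0(x),j(T)}\,g(x)\le\delta^{1/2}$$
outside a set of size $O(\delta^{p_1/2}|T|)$. Sum over the tops and take $p_1$ large. ∎

### 6.2. Summation over sizes

Let $E$ be the union of all the sets $E_\delta$ and all the sets from Lemma 6.1. Then $|E|\lesssim\|f\|_p^p$.

Fix a good $x\notin E$, a phase $\Theta$, and $j_0\le j_1$. For each $\delta$, consider those $j\in[j_0,j_1]$ for which
$$\delta<\max_{j\le i\le j_1}\mathfrak a_i(\Theta)\le2\delta.$$
If there are any,  they form an interval $[j_2,j_3]$, and $\mathfrak a_{j_3}(\Theta)>\delta$. Scales that belong to none of these intervals have size zero and contribute nothing.

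Take $(I,R)$ from Proposition 3.2(i) at scale $j_3$, and put $j_4=j_3-L$. The scales of the interval above $j_4$ contribute $O(L\delta)$. For $j\le j_4$ we have $\|\Theta-R\|_{x,j}\le\delta2^{j-j_4}$. By (2.5), we may replace $\Theta$ by $R$ on $[j_2,j_4]$ with total error $O(\delta)$, and the sizes of $fe(R)$ are $O(\delta)$ there. Lemma 6.1 then bounds the contribution of $[j_2,j_3]$ by $O(\delta^{1/2})$.

Only $\delta<\max_{j_0\le j\le j_1}\mathfrak a_j(\Theta)$ occur. Summing over them proves the proposition. ∎

## 7. Major arcs estimate: Proof of Proposition 3.4

In this section $\epsilon$ is arbitrarily small, and we absorb powers of $L$ and fixed powers of $H^\epsilon$ by relabelling it. In Subsections 7.1–7.3 we assume $k\ge2$. Put $j_0=10kL$. The scales $j<j_0$ contribute $O(H^\epsilon)$ to the $\mathbf V^s$ norm by (3.1), so we omit them and assume $j_2\ge j_0$.

### 7.1. The exceptional set

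Fix $2<\varrho<r$, and consider the $\ell^2(\Xi_H)$-valued function $\mathbf g=(ge_\xi)_{\xi\in\Xi_H}$. If $M_2g(x)\le1$ and $j\ge j_0$, the large sieve inequality gives $\mathfrak a_j(x,\mathbf g)\lesssim1$. By Lemma 4.1 with $p_1$ large,
$$\mathcal S_{j_0,j(I)}\,\mathbf g(x)\le H^\epsilon\tag{7.1}$$
for all such $x\in I$ outside a set of size $O(H^{-2}|I|)$.

Next, consider the dyadic cubes $I'\subset I$ that contain a point with $M_2g\le1$. Apply Lemma 4.2 to $g1_{S^*}$, where $S$ is any dyadic cube. It shows that these cubes satisfy
$$\sum_{I'\subset S}|I'|\,\mathfrak b_{I'}(g)^2\lesssim L|S|.$$
The John–Nirenberg inequality for Carleson sequences gives
$$\sum_{j\le j(I)}\mathfrak b_{I_j(x)}(g)^2\lesssim H^\epsilon\tag{7.2}$$
for all $x\in I$ with $M_2g(x)\le1$, again outside a set of size $O(H^{-2}|I|)$.

Let $E$ be the union of these two sets. From now on, fix $x\in I\setminus E$ with $M_2g(x)\le1$.

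### 7.2. Estimates across the rationals

For a kernel $\Psi$, define a vector indexed by $\gamma\in\Gamma_H$ by
$$[\Psi](\gamma)=\sum_y\Psi(y)e(\gamma P(y))g(x-y).$$
Put $\kappa_i(\beta)=\sum_yK_i(y)e(\beta P(y))$. For $j_0\le i\le j_2$, let
$$\mathbf k_i=[K_i],\qquad\mathbf m_i=[\varphi_i],\qquad\mathbf u_i(\beta)=[K_ie(\beta P)-\kappa_i(\beta)\varphi_i].$$
For all other $i$, set these vectors equal to zero. Let $\omega_i=\{\beta:|\beta|\le(H2^{-i})^k\}$. By (3.2),
$$\|\kappa_i\|_{\mathbf V^s(\omega_i)}\lesssim H^\epsilon\qquad(i\ge j_0-2L).\tag{7.3}$$

The function $z\mapsto e(\gamma P(x-z))$ is periodic, so it equals $\sum_{\xi\in\Xi_H}S_\gamma(\xi)e_\xi(z)$ with $|S_\gamma(\xi)|\le1$. Hence
$$[\Psi]=\mathcal L(\Psi*\mathbf g(x)),\qquad\text{where }(\mathcal Lv)(\gamma)=\sum_\xi S_\gamma(\xi)v_\xi.$$
The number $(\mathcal Lv)(\gamma)$ is the mean value of $e(\gamma P(x-z))\sum_\xi v_\xi e_{-\xi}(z)$. Letting $j\to\infty$ in (3.2), we get $\|\mathcal L\|_{\ell^2\to\ell^s}\lesssim H^\epsilon$. So (7.1) gives, with values in $\ell^s(\Gamma_H)$,
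$$\Big\|\Big(\sum_{i\le j}\mathbf k_i\Big)_j\Big\|_{\mathbf V^\varrho}+\|(\mathbf m_j)_j\|_{\mathbf V^\varrho}\lesssim H^\epsilon.\tag{7.4}$$

For $j_0\le i\le j_2$, the quantity
$$\mathcal U_i=\Big(\sum_\gamma\|\mathbf u_i(\cdot)(\gamma)\|^s_{\mathbf V^s(\omega_i)}\Big)^{1/s}$$
is a seminorm in $g$, and it has two bounds. First, (3.2) and (7.3) give
$$\mathcal U_i\lesssim H^\epsilon\langle|g|^2\rangle^{1/2}_{I_i(x)^*}.$$
Second, the kernel defining $\mathbf u_i(\beta)$ and its $\beta$-derivative both have sum zero. On $\omega_i$, their Lipschitz constants are $O(H^k2^{-i(n+1)})$ and $O(H^k2^{ki}2^{-i(n+1)})$. Integrating in $\beta$ and summing over $\gamma$ gives
$$\mathcal U_i\lesssim H^{2k+2}\sum_{\xi\in\Xi_H}o_{I_i(x)}(ge_\xi).$$
Together these imply $\mathcal U_i\lesssim H^\epsilon\mathfrak b_{I_i(x)}(g)$. By (7.2),
$$\Big(\sum_i\mathcal U_i^2\Big)^{1/2}\lesssim H^\epsilon.\tag{7.5}$$

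### 7.3. Decomposition on an arc

The function under consideration vanishes outside the disjoint arcs $\mathfrak M_{j_0}(\gamma)$. On such an arc, write $\lambda=\gamma+\beta$. For $\beta\ne0$, define $j$ by
$$2^{-k(j+1)}<|\beta|\le2^{-kj}.$$
Then $j\ge j_0-L$. For $i\ge j_0$, we have $w_i(\lambda)=1$ exactly when $i\le j+L$.

We claim that there are constants $c_\pm$, chosen according to the sign of $\beta$, such that
$$\sum_{j-L<i\le j+L}\kappa_i(\beta)=c_\pm+O(H^{-1}).\tag{7.6}$$
Put $\kappa(t)=\int_{\mathbb R^n}K_0(y)e(tP(y))\,dy$. Since $\int K_0=0$, and by van der Corput's estimate [SW, Proposition 2.1],
$$|\kappa(t)|\lesssim\min\{|t|,|t|^{-1/k}\}.$$
The same bounds hold for smooth annular pieces of $K$ at non-dyadic radii. Thus $\sum_{i\in\mathbb Z}\kappa(2^{ki}\beta)$ equals the principal value of $\int K(y)e(\beta P(y))\,dy$, taken with smooth radial cutoffs at arbitrary radii. By the homogeneity of $K$ and $P$, this depends only on the sign of $\beta$.

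The terms outside the range in (7.6) contribute $O(H^{-1})$. Inside that range, $\kappa_i(\beta)=\kappa(2^{ki}\beta)+O(H^k2^{-i})$. This proves (7.6).

For $i\le j-L$ we replace $e(\beta P)$ by $1$, with total error $O(H^{-k})$. Using (7.6), we see that up to an error $O(H^{-1})$ our function is the $\gamma$-component of
$$\sum_{i\le j-L}\mathbf k_i+c_\pm\mathbf m_j+\sum_{j-L<i\le j+L}\big(\mathbf u_i(\beta)+\kappa_i(\beta)(\mathbf m_i-\mathbf m_j)\big).\tag{7.7}$$
For $j>j_2+L$ this equals $\sum_i\mathbf k_i$, which is also the value at $\beta=0$. By (2.1), it remains to bound the $\ell^r$ norm in $\gamma$ of the $\mathbf V^r$ norm in $\beta$ of (7.7).

The first two terms depend on $\beta$ only through its sign and $j$. They contribute $O(H^\epsilon)$ by (7.4) and Lemma 2.1, since $r>s$ and $r>\varrho$.

For the last sum, apply (2.1) to the intervals on which $j$ and the sign of $\beta$ are constant. Such an interval lies in $\omega_i$ whenever $i\le j+L$. Telescope $\mathbf m_i-\mathbf m_j$ and use (7.3). The contribution is at most a constant times
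$$L\Big(\sum_i\mathcal U_i^r\Big)^{1/r}+L^2H^\epsilon\Big(\sum_i\|\mathbf m_{i+1}-\mathbf m_i\|_{\ell^s}^r\Big)^{1/r}.$$
By (7.4) and (7.5), this is $O(H^\epsilon)$ after relabelling $\epsilon$. This proves the proposition for $k\ge2$.

### 7.4. The case $k=n=1$

We may assume that $P(y)=y$ and $K(y)=1/y$. Put $g'=g1_{I^*}$ and
$$\mathcal W(x)=\Big\|\lambda\mapsto\sum_{y\ne0}g'(x-y)\frac{e(\lambda y)}y\Big\|_{\mathbf V^r(\mathbb T)}.$$
Inserting the factor $\chi(2^{-j_2}y)$ amounts to convolving in $\lambda$ with a measure of bounded mass. So the $\mathbf V^r$ norm of (3.5) is $O(\mathcal W(x))$.

Let $\mathcal C_r$ be the variational Carleson operator on $\mathbb R$. It is the $r$-variation in $\lambda$ of $\int_{-\infty}^\lambda\hat F(\theta)e(t\theta)\,d\theta$. Since $r>2$, the theorem of [DDU] gives, for test functions $F_1$ and $F_2$, a sparse family of intervals $S$ such that
$$\int(\mathcal C_rF_1)\,|F_2|\lesssim\sum_S|S|\,\langle|F_1|^2\rangle_S^{1/2}\langle|F_2|\rangle_S.\tag{7.8}$$

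Put $F=\sum_mg'(m)\phi(\cdot-m)$, where $\phi\ge0$ is smooth and even, is supported in $[-\frac1{10},\frac1{10}]$, and has integral $1$. For $\tau\in[\frac15,\frac25]$ and $\lambda\in[0,1]$,
$$\int F(x+\tau-t)e(\lambda t)\frac{dt}t=e(\lambda\tau)\hat\phi(\lambda)\sum_{y\ne0}g'(x-y)\frac{e(\lambda y)}y+\sum_yg'(x-y)e(\lambda y)\varepsilon_y(\lambda),$$
where $\|\varepsilon_y\|_{C^1}\lesssim(1+|y|)^{-2}$. The last sum has $\mathbf V^r$ norm at most a constant times
$$\sum_y|g'(x-y)|(1+|y|)^{1/r-2}\lesssim Mg(x).$$
Also, $\hat\phi$ is smooth and bounded below on $[0,1]$. Hence $\mathcal W(x)\lesssim\mathcal C_rF(x+\tau)+Mg(x)$.

Let $E$ be the set of $x\in I$ with $M_2g(x)\le1$ and $\mathcal W(x)>C'H^\epsilon$, where $C'$ is a large constant. Put $E'=E+[\frac15,\frac25]$, and regard $I$ as a real interval containing $E'$. If an interval $S$ meets $E'$, then
$$\langle|F|^2\rangle_S\lesssim\min\{1,|I|/|S|\}\lesssim\inf_SM1_I.$$
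By (7.8), sparseness and Hölder's inequality, for every $2<p_1<\infty$,
$$H^\epsilon|E|\lesssim\int(M1_I)^{1/2}\,M1_{E'}\lesssim|I|^{1/p_1}|E|^{1-1/p_1}.$$
Taking $p_1$ large gives $|E|\lesssim H^{-2}|I|$. ∎

## 8. Proof of Theorem 1.2

### 8.1. Restriction exponents

By Lemma 2.2(i), the sum of $e(\lambda P)$ over a dyadic cube of side $N$ has modulus at least $\eta N^n$ only on a set of $\lambda$ of measure $O(\eta^{-C}N^{-k})$. Its $L^{s/2}$ norm is therefore $O(N^{n-2k/s})$ for large $s$. Cover the ball in (1.3) by boundedly many such cubes. A $TT^*$ argument and Young's inequality then give (1.3).

Let $n=1$ and $P=y^k$. For $k=1$, (1.3) with $s=2$ is Plancherel's identity. For $k=2$, (1.3) with $s=4$ follows from the divisor bound for sums of two squares.

For $k\ge3$ and $s=k(k+1)$, the theorem of Bourgain, Demeter and Guth [BDG] states that
$$\Big\|\sum_{|y|\le N}b(y)e(\lambda_1y+\dots+\lambda_ky^k)\Big\|_{L^s(\mathbb T^k)}\lesssim N^\epsilon\|b\|_2.$$
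Expand the $s$-th moment in (1.3), and sum over the $O(N^{k(k-1)/2})$ possible values of the differences of the lower power sums. Since $k(k-1)/2=s/2-k$, this proves (1.3).

Let $n\ge2$ and $P=|y|^{2m}$. Put $b'(t)=\sum_{|y|^2=t}b(y)$. The standard bound for representations as sums of squares gives $\|b'\|_2\lesssim N^{n/2-1+\epsilon}\|b\|_2$. Now apply the one-dimensional estimate for $t^m$ on $[0,N^2]$.

A norm form takes each value $O(N^\epsilon)$ times on $|y|\le N$, by the divisor bound for ideals and Dirichlet's unit theorem. Plancherel's identity then gives (1.3) with $s=2$.

### 8.2. Necessary conditions

First take $f=1_{\{0\}}$. For $N\ge|x|>0$ we have $\mathscr C_N^{\lambda P}f(x)=K(x)e(\lambda P(x))$. On an open cone where $\Omega P\ne0$, its variation is at least a constant times
$$|K(x)|\,|P(x)|^{1/r}\sim|x|^{k/r-n}.$$
This belongs to $\ell^p$ only if $r>kp'/n$.

Next, let $f$ consist of independent random signs on $B(0,2N)$, with $N$ a large integer. Fix $|x|\le N$ and put $u(\lambda)=\mathscr C_N^{\lambda P}f(x)$. By Hölder's inequality along the progressions of step $N^{-k}$,
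$$\|u\|_{\mathbf V^r}\gtrsim N^{k/r}\int_0^1|u(\lambda+N^{-k})-u(\lambda)|\,d\lambda.$$
By Khintchine's inequality, the expectation of the integrand is comparable to
$$\Big(\sum_{0<|y|\le N}|K(y)|^2\,|e(P(y)N^{-k})-1|^2\Big)^{1/2}\gtrsim N^{-n/2}.$$
Thus (1.4) forces $N^{k/r-n/2}\lesssim1$, that is, $r\ge2k/n$. ∎
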